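\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[british]{babel}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{hyp}{Hypothesis C}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}\newcommand{\cO}{\mathcal O}\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}\newcommand{\cN}{\mathcal N}\newcommand{\rH}{\mathrm H}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\ur}{\mathrm{ur}}\newcommand{\vt}{\vartheta}
\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
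\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Det}{Det}\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\cor}{cor}\DeclareMathOperator{\adj}{adj}

\title{Ideal classes of order four in monogenised cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assuming a standard conjecture on short sums of Jacobi symbols, we determine the average size of the $4$-torsion subgroup of the class group of monogenised cubic fields ordered by height. It is $13/8$ for totally real fields and $5/2$ for complex fields. We also treat $n$-monogenised fields, and exhibit families in which the average is the one predicted by Cohen, Lenstra and Martinet. We write the size of the $4$-torsion as a sum of Artin symbols over rational points of a Lagrangian Grassmannian, and show that along each line in this variety the Artin symbol is a Jacobi symbol of a linear form.
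\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The heuristics of Cohen--Lenstra \cite{CL} and Cohen--Martinet \cite{CM} predict, for each finite abelian group $A$ of order prime to the degree, the average number of surjections from the class group of a number field onto $A$. Davenport and Heilbronn \cite{DH} computed this \emph{$A$-moment} for quadratic fields and $A=\Z/3\Z$. Bhargava \cite{Bh} computed it for cubic fields and $A=\Z/2\Z$.

The moments can change when a global condition is imposed on the fields. Bhargava--Hanke--Shankar \cite{BHS} found that the $\Z/2\Z$-moment doubles for cubic fields whose ring of integers has one generator. Shankar--Siad--Swaminathan \cite{SSS} obtained upper bounds which indicate a further increase when that generator is a unit. Bhargava--Shankar--Swaminathan \cite{BSS1,BSS2} bounded the $(\Z/2\Z)^2$-moment of the monogenised family.

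In each of these results $A$ is killed by a prime, so only the rank of the class group is visible. For the $2$-part of the class group of a quadratic field, Fouvry--Kl\"uners \cite{FK} and Smith \cite{Sm} see much more, but they start from genus theory. We know of no earlier determination of a $\Z/p^2\Z$-moment, for $p$ prime to the degree, in a natural family of number fields of fixed degree.

In this paper we determine the $\Z/4\Z$-moment for monogenised and $n$-monogenised cubic fields. The result is conditional on the following statement, in which no number field appears.

\begin{hyp}
As $H\to\infty$, we have $\sum_{M<j\le M+H}\bigl(\frac jq\bigr)=o(H)$, uniformly in $M$ and in odd squarefree $q$ with $1<q\le H^{13}$.
\end{hyp}

This is a weak form of Conjecture $C_{13}$ of Friedlander--Iwaniec--Mazur--Rubin \cite{FIMR}, which asks for a power saving. Burgess \cite{Bu} proved it with $13$ replaced by any number less than $4$. We have not been able to remove Hypothesis C. It is used once, in \S\ref{sec-off}, and every other step is unconditional.

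\subsection{Results on monogenised cubic fields}

An \emph{$n$-monogenised} cubic field is a cubic field $K$ together with a primitive element $\omega\in\cO_K/\Z$ such that $[\cO_K:\Z[\omega]]=n$. It is \emph{monogenised} if $n=1$. The characteristic polynomial of $3\omega-\Tr\omega$ has the form $f=x^3-3Ix-J$. We order such fields by the height
\[\rH(f)=\max\{|I|^{1/2},|J/2|^{1/3}\},\]
which for fixed $n$ is the ordering of \cite{BHS}.

\begin{thm}\label{main1}
Assume Hypothesis C. When monogenised cubic fields are ordered by height, the average size of $\Cl(K)[4]$ is $13/8$ over totally real fields and $5/2$ over complex fields. The average size of the $4$-torsion in the narrow class group of the totally real fields is $3$.
\end{thm}

The average number of classes of order exactly $4$ is therefore $1/8$ or $1/2$. These are twice the Cohen--Lenstra--Martinet values. It follows that at least $15/16$ of the totally real fields, and at least $3/4$ of the complex ones, have no class of order $4$.

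\begin{thm}\label{main2}
Assume Hypothesis C, and write $n=m^2k$ with $k$ squarefree. Over $n$-monogenised cubic fields, the three averages in Theorem \ref{main1} are respectively
\[\frac{21+5\rho}{16},\qquad \frac{7+3\rho}{4},\qquad \frac{9+3\rho}{4},\]
where $1/\rho$ is the sum of the divisors of $k$. If $k>1$ and we keep only the fields of discriminant prime to $k$, then the same formulae hold with $\rho=0$.
\end{thm}

The values $21/16$ and $7/4$ at $\rho=0$ are those predicted for the family of all cubic fields.

\subsection{Results on more general families}

Write $\Delta(f)$ for the discriminant of $f=x^3-3Ix-J$, and put $K_f=\Q[x]/(f)$. For each prime $p$ choose a compact open set $\Sigma_p\subset\Z_p^2$ on which $\Delta\ne0$. For large $p$, we require that $\Sigma_p$ be defined modulo $p^2$, contain every $f$ with $p^2\nmid\Delta(f)$, and contain only \emph{maximal} $f$, meaning that $\Z_p[x]/(f)$ is a maximal order. An \emph{acceptable family} $\Sigma$ consists of the irreducible integral $f$ that lie in every $\Sigma_p$ and have $\Delta(f)$ of a given sign. Let $u\in\{1,2\}$ be the unit rank of its fields, and let $\Sigma_X=\{f\in\Sigma:\rH(f)<X\}$.

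\begin{thm}\label{main3}
Assume Hypothesis C. For every acceptable family,
\[\sum_{f\in\Sigma_X}\bigl(\#\Cl(K_f)[4]-\#\Cl(K_f)[2]\bigr)=2^{-u}\sum_{f\in\Sigma_X}\bigl(\#\Cl(K_f)[2]-1\bigr)+o(X^5).\]
For totally real fields, the same holds with $\Cl$ replaced by $\Cl^+$ on the left and $2^{-u}$ replaced by $1$ on the right.
\end{thm}

Thus whatever excess of classes of order $2$ a family has, it has the same relative excess of classes of order $4$.

\subsection{Discussion of the proof}\label{sec-discuss}

For a cubic field $K$, let $\Sel(K)$ be the group of $\alpha\in K^\times/K^{\times2}$ of positive norm such that $(\alpha)$ is the square of an ideal. Let $\Sel^+(K)$ be its totally positive part. Let $\Sel^\ur(K)$ be the subgroup on which the character $\chi_\alpha$ of $K(\sqrt\alpha)/K$ is unramified at all places. Put
\[\langle\alpha_1,\alpha_2\rangle=\chi_{\alpha_1}(\fa_2)\qquad\text{for }\alpha_1\in\Sel^\ur(K),\ \alpha_2\in\Sel(K),\ \fa_2^2=(\alpha_2).\]
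The sum of all these symbols is $2^u\#\Cl(K)[4]$. Pairs with a trivial entry give the main term in Theorem \ref{main3}, and the other pairs cancel.

\begin{thm}\label{main4}
Let $\Sigma$ be acceptable, and let $\Sel^*$ be either $\Sel$ or $\Sel^+$.
\begin{enumerate}
\item[\rm(a)] The sum of $\langle\alpha,\alpha\rangle$ over $f\in\Sigma_X$ and $1\ne\alpha\in\Sel^\ur(K_f)$ is $o(X^5)$.
\item[\rm(b)] Assume Hypothesis C. The sum of $\langle\alpha_1,\alpha_2\rangle$ over $f\in\Sigma_X$ and distinct nontrivial $\alpha_1\in\Sel^\ur(K_f)$, $\alpha_2\in\Sel^*(K_f)$ is $o(X^5)$.
\end{enumerate}
\end{thm}

In \S\ref{sec-param} we parametrise the pairs $(\alpha_1,\alpha_2)$ by Lagrangian subspaces of $2\otimes2\otimes2$. This compactifies the space of self-adjoint $4\times4$ matrices used in \cite{BSS1}, from which we take the idea of regarding one class as a quartic field and the other as a class over that field. Triples of binary quartics also underlie Fisher's formula \cite{Fi} for the Cassels--Tate pairing.

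Each line in the Lagrangian Grassmannian gives a pencil of quartics whose base locus is twice an ideal. In \S\ref{sec-symbol} we show that along such a line the symbol is, up to local factors, a Jacobi symbol of a linear form. Its modulus divides the norm of that ideal. Moving in a direction that fixes the modulus is also the strategy of \cite{FIMR} for the spin symbol.

A typical point of height $X$ lies on lines that carry about $X^{1/2}$ such points and have modulus about $X^3$. This is outside the range of Burgess, which is why Hypothesis C is needed. In \S\ref{sec-count} we reduce the sum to a sum over lines, using Bhargava's averaging method. In \S\ref{sec-sieve} we prove the tail estimate that lets us restrict to maximal orders, so that the theorems are equalities and not just upper bounds. The proofs are completed in \S\ref{sec-proofs}.

\section{Orbit parametrisations}\label{sec-param}

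Let $k$ be a field of characteristic zero. Let $f\in k[x]$ be a monic separable cubic of trace zero, and put $K=k[\theta]=k[x]/(f)$. Let $E$ be the kernel of the norm on $\mathrm{Res}_{K/k}\,\mu_2$. Then $H^1(k,E)$ is the group of classes of square norm in $K^\times/K^{\times2}$.

\subsection{One class}

Let $\HH$ be a quaternion algebra. Give the pure quaternions $\HH^0$ the quadratic form $x\mapsto x^2$, and let $\cC\subset\PP(\HH^0)$ be its conic. Let $V_\HH$ be the five-dimensional space of self-adjoint operators on $\HH^0$ modulo scalars. An element $B\in V_\HH$ is the same as a section of $\cO_\cC(2)$, which is a binary quartic form when $\HH$ is split.

If the traceless representative of $B$ has characteristic polynomial $f$, then $\HH^0$ is isometric to $K$ with the form
\begin{equation}\label{eq-trace}
\Tr\bigl(\alpha xy/f'(\theta)\bigr),
\end{equation}
and $B$ acts as $\theta$. The class $\alpha=\alpha(B)$ gives a bijection between $H^1(k,E)$ and pairs consisting of an algebra $\HH=\HH(\alpha)$ and an $\HH^\times/k^\times$-orbit with polynomial $f$. The stabiliser is $E$. See \cite{BG,BGW}.

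The zero scheme $\operatorname{Spec}L\subset\cC$ of $B$ is the $E$-torsor with class $\alpha$. So the quartic algebra $L$ has resolvent $K$, and $B$ has a rational zero exactly when $\alpha=1$. If $K$ is a field and $\alpha\ne1$, then $L$ is a field. The preimage of $E$ in $\mathrm{GL}_2$ is a Heisenberg group, so \cite[Proposition 2.9]{PR} gives
\begin{equation}\label{eq-cup}
[\HH(\alpha_1)]+[\HH(\alpha_2)]+[\HH(\alpha_1\alpha_2)]=\cor_{K/k}(\alpha_1,\alpha_2)\quad\text{in }\mathrm{Br}(k).
\end{equation}

\subsection{Two classes}

Give $W=k^2\otimes k^2\otimes k^2$ the symplectic form $\det^{\otimes3}$. Let $Z\subset\wedge^4W$ be the cone of Pl\"ucker vectors of Lagrangian subspaces $\Lambda$. After twisting by the similitude character, $G=\PGL_2^3$ acts on $Z$.

For $\xi\in k^2$, the tensors with $\xi$ in the $i$th slot form a Lagrangian $\Lambda_{i,\xi}$. Pairing $z\in Z$ with its Pl\"ucker vector gives a binary quartic $B_i(z)$ in $\xi$. It is linear in $z$, and it vanishes at $\xi$ exactly when $\Lambda$ meets $\Lambda_{i,\xi}$.

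Write $W=W_4\otimes\langle e_0,e_1\rangle$, where $W_4$ is the split quadratic space of rank $4$. If $\Lambda$ is transverse to $W_4\otimes e_1$, then $z=z(a,T)$ is $a$ times the Pl\"ucker vector of the graph of a self-adjoint operator $T$ on $W_4$. In this chart
\[B_3(z)=g(x)=a\det(x-T).\]
Up to constants, $B_1$ and $B_2$ are the compressions of $a\wedge^2T$ to the two summands $\wedge^2_\pm W_4$. Let $w_1,\dots,w_4$ be an orthonormal eigenbasis for $T$, with eigenvalues $\vt_i$. Then $w_1\wedge w_2\pm w_3\wedge w_4$ are eigenvectors of these compressions, with eigenvalue $\frac a2(\vt_1\vt_2+\vt_3\vt_4)$. This is a root of the resolvent cubic of $g$. We may therefore scale the three maps $B_i$ so that they have one characteristic polynomial $f_z$. Put $\Delta(z)=\Delta(f_z)$ and $\alpha_i=\alpha(B_i(z))$.

An element of $H^1(k,G)$ is a triple of quaternion algebras $\HH_i$. Twisting gives a group $G=\prod\HH_i^\times/\mathbb G_m$, a variety $Z$, and linear maps $B_i\colon Z\to V_{\HH_i}$. We call the triple \emph{coherent} if $\HH_1\otimes\HH_2\otimes\HH_3$ is split. In that case $Z$ is again the cone of Lagrangians in a symplectic space $W$ of dimension $8$.

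For an isotropic subspace $U$ of dimension $3$, the plane $\ell_U=\wedge^3U\wedge U^\perp$ lies in $Z$. We call it a \emph{line}. In the chart, the lines through $z$ are given by $z(a,T+jww^*)=z+jz'$ with $w\in W_4$. If $w=\sum c_iw_i$, then
\begin{equation}\label{eq-gamma}
B_3(z')=-a\langle w,\adj(x-T)w\rangle,\qquad B_3(z')(\vt_i)=-g'(\vt_i)c_i^2 .
\end{equation}
So the resultant of $B_3(z)$ and $B_3(z')$ is $\cN^2$, where $\cN=\pm a^4\det(w,Tw,T^2w,T^3w)$. The function $\cN$ is regular and $G$-invariant on the variety of bases $(z,z')$ of lines, because its square is. It is therefore defined on every twist.

Suppose that $\Delta(z)\cN\ne0$. Let $\operatorname{Spec}L$ be the zero scheme of $B_3(z)$, and let $x\in\HH_3^0\otimes L$ represent its tautological point. The cross product of the gradients at $x$ of the two quadrics defining this scheme is a multiple of $x$. We scale $x$ so that the multiplier is $1$, and put
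\[\gamma=B_3(z')(x)\in L^\times.\]
The function $\cN$ supplies a square root $N\in k$ of $\Nm\gamma$, depending algebraically on $(z,z')$. Let $\tilde E$ be the kernel of the norm on $\mathrm{Res}_{L/k}\,\mu_2$, so that $\tilde E/\mu_2=E$. The pairs $(\gamma,\pm N)$, taken modulo pairs $(t^2,\Nm t)$, are classes in $H^1(k,\tilde E)$.

\begin{lemma}\label{lem-pm}
For a suitable sign of $\cN$, the classes $\alpha_1$ and $\alpha_2$ are the images in $H^1(k,E)$ of $(\gamma,-N)$ and $(\gamma,N)$. They are represented by $\alpha_-$ and $\alpha_+$, where
\[\alpha_\pm=\gamma_1\gamma_2+\gamma_3\gamma_4\pm2N\in K,\]
whenever these elements are invertible. Moreover $\Nm\alpha_+=y^2$, where $y=e_3(\gamma)+Ne_1(\gamma)$ and the $e_i(\gamma)$ are the elementary symmetric functions of the conjugates $\gamma_i$.
\end{lemma}

\begin{proof}
Choose $s_i=\sqrt{\gamma_i}$ with product $N$. Then $\alpha_\pm=(s_1s_2\pm s_3s_4)^2$. This identifies the images of $(\gamma,\pm N)$, and multiplying the three conjugates of $s_1s_2+s_3s_4$ gives $y$.

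Square classes can be compared after a regular extension of $k$. So we may assume that the $\HH_i$ are split, and work in the chart with $w$ general. Up to a constant, $f'(\theta)$ equals $(\vt_1-\vt_3)(\vt_1-\vt_4)(\vt_2-\vt_3)(\vt_2-\vt_4)$. Computing with the representative \eqref{eq-gamma} of $\gamma$, we find that $\alpha_\pm$ is a constant times
\[f'(\theta)\bigl(c_1c_2(\vt_1-\vt_2)\pm c_3c_4(\vt_3-\vt_4)\bigr)^2 .\]
The bracket is an eigencoordinate of the projection of $w\wedge Tw$ to $\wedge_\pm^2W_4$. By \eqref{eq-trace}, the displayed element represents $\alpha_1$ or $\alpha_2$ up to $k^\times$. The constant is a square, since both classes have square norm.
\end{proof}

\begin{proposition}\label{prop-rational}
The map $z\mapsto(\alpha_1,\alpha_2)$ is a bijection from the $G(k)$-orbits with $f_z=f$, over all coherent triples, to the pairs in $H^1(k,E)^2$ with $\cor(\alpha_1,\alpha_2)=0$. We have $\alpha_3=\alpha_1\alpha_2$, and the stabiliser of $z$ is $E^2$.
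\end{proposition}

\begin{proof}
Over $\bar k$, the third factor of $G$ is transitive on quartics with polynomial $f$. The first two factors, which form $\mathrm{PSO}(W_4)$, are transitive on operators $T$ with given separable characteristic polynomial. So the fibre over $f$ is one orbit, and its stabiliser is a subgroup of $E^3$ of order $16$. Even sign changes of the $w_i$ give the elements $(e,e,1)$. By symmetry, the stabiliser is $\{e_1e_2e_3=1\}$.

Choose $g$ with polynomial $f$, with $a\ne0$ and with a rational root. Let $T$ be multiplication by $\vt$ on the split space $(L,\Tr(xy/g'(\vt)))$. Taking $w=1$ in \eqref{eq-gamma} gives a constant, so all three classes are trivial by Lemma \ref{lem-pm}. Twisting this base point identifies $H^1(k,E^2)$ with the set of orbits over all triples \cite{BGW}. Now apply \eqref{eq-cup}.
\end{proof}

\subsection{Integral orbits}

From now on $S$ is a finite set of places of $\Q$. It contains $\infty$, $2$, $3$ and the primes in the constants above.

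\begin{proposition}\label{prop-integral}
Let $p\notin S$, and let $f\in\Z_p[x]$ be maximal. Work with the split triple over $\Z_p$.
\begin{enumerate}
\item[\rm(a)] If $B$ has polynomial $f$, then the number of $h\in\PGL_2(\Q_p)/\PGL_2(\Z_p)$ with $h^{-1}B$ integral is $1$ if $\alpha(B)$ has even valuations, and $0$ otherwise.
\item[\rm(b)] If $f_z=f$, then the number of $h\in G(\Q_p)/G(\Z_p)$ with $h^{-1}z$ integral is $1$ if $\alpha_1,\alpha_2$ have even valuations, and $0$ otherwise.
\item[\rm(c)] Let $(z,z')$ be a $\Z_p$-basis of a line, with $f_z=f$ and $\cN\ne0$. The zero scheme of $B_3(z)$ is $\operatorname{Spec}\cO_L$, and $B_3(z')$ cuts out on it the square of an ideal $\fb$. In the chart, $\fb=w\fa^{-1}$ for a fractional ideal $\fa$ independent of $w$.
\end{enumerate}
\end{proposition}

\begin{proof}
A $B$-stable lattice is a fractional ideal $\fa$ of $K$. By \eqref{eq-trace} it is self-dual exactly when $\alpha\fa^2=(1)$. This proves (a), and the uniqueness and necessity in (b).

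Suppose that the $\alpha_i$ have even valuations, so that they become trivial over $\Q_p^\ur$. By (a) we may take $g$ integral. It is nonzero modulo $p$ because $f$ is maximal, so we may take $a$ to be a unit. Since $\alpha_3$ is unramified, $L$ and $K$ have the same discriminant. Hence $\Z_p[\vt]=\cO_L$.

Write $W_4=(L,\Tr(\delta xy))$. By \eqref{eq-gamma}, we have $B_3(z')(\vt)=-\delta g'(\vt)w^2$. Lemma \ref{lem-pm} shows that over $\Q_p^\ur$ this is a constant times a square. So $\delta g'(\vt)\fa^2=(p^e)$ for some ideal $\fa$ and integer $e$. Thus $\fa$ is a $T$-stable lattice that is self-dual up to a scalar. The group $\PGL_2(\Q_p)^2$ is transitive on homothety classes of such lattices, which proves (b). If $z$ is already integral, take $\fa=W_4(\Z_p)$ and $e=0$ to get (c).
\end{proof}

\section{The Artin symbol along a line}\label{sec-symbol}

Fix a coherent triple over $\Q$ that is split outside $S$, with an integral structure that is the standard one at each $p\notin S$. Call $z\in Z(\Q)$ \emph{generic} if $f_z$ is irreducible and $\alpha_1,\alpha_2,\alpha_3\ne1$. Call it \emph{admissible} if, in addition, $z$ is integral and $f_z$ is maximal outside $S$, with $\alpha_1\in\Sel^\ur(K)$ and $\alpha_2\in\Sel(K)$. For admissible $z$, put $\sgn(z)=\langle\alpha_1,\alpha_2\rangle$.

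Let $D(z,z')$ be the product of $N$, $\Nm(\alpha_+\alpha_-)$ and the discriminant of $\gamma$. By \eqref{eq-gamma}, if $\Delta(z)\ne0$ then $D$ is nonzero for a general line through $z$. In this section, ideals of $L$ are taken away from $S$.

\begin{lemma}\label{lem-recip}
Let $(z,z')$ be a basis of a line over the $S$-integers, with $z$ admissible and $D(z,z')\ne0$. Then
\[\sgn(z)=\chi_\gamma(\fb)\prod_{v\in S}\epsilon_v(z,z').\]
Here $\epsilon_v$ is a fourth root of unity that depends only on $(z,z\wedge z')$ over $\Q_v$, and is locally constant. The factor $\epsilon_\infty$ is unchanged by positive scalings of $z$ and $z'$.
\end{lemma}

\begin{proof}
The Jacobian of a complete intersection generates its different $\fd$. So our scaling of $x$ makes its coordinates generate $\fd^{-1}$, and $(\gamma)=\fc^2$ with $\fc=\fb\fd^{-1}$.

The global root number of the quadratic character $\chi_\gamma$ is $1$. At an unramified prime, the local root number is the value of $\chi_\gamma$ on the local different \cite{Ta}. Hence $\chi_\gamma(\fd)$ is the inverse of the product of the root numbers above $S$. These are locally constant by Krasner's lemma. It therefore suffices to prove that
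\begin{equation}\label{eq-recip}
\langle\alpha_1,\alpha_2\rangle=\chi_\gamma(\fc)\prod_{v\in S}(-N,y)_v\prod_{\fq\mid S}\chi_{\alpha_1}(\fq)^{v_\fq(\alpha_+)/2},
\end{equation}
where $\fq$ runs over finite primes of $K$.

Both sides are unchanged when $(\gamma,N)$ is multiplied by $(t^2,\Nm t)$, provided that $t\in L$ is close to $1$ at the primes in $S$ and close to a positive real scalar at infinity. Prime ideals equidistribute in the idele class group modulo $\R_{>0}$ and the units outside $S$ \cite[Chapter XV]{La}. So we may assume that $\fc=\fp$ is a prime of degree one over a prime $p$ that is unramified in $L$.

Now $N$ is $p$ times an $S$-unit. Let $\gamma_1\in\Q_p$ be the conjugate attached to $\fp$. Then $y\equiv\gamma_2\gamma_3\gamma_4=N^2/\gamma_1\pmod p$. Hence $p\nmid y$, and $(-N,y)_p=\chi_\gamma(\fp)$.

If $\fq\nmid S$ divides $\alpha_+$, then $\alpha_-\equiv-4N\pmod\fq$, which is a unit. Since $\Nm\alpha_+=y^2$, the primes outside $S$ contribute $\prod_{q\notin S\cup\{p\}}(-N,y)_q$ to $\langle\alpha_1,\alpha_2\rangle$. Hilbert reciprocity gives \eqref{eq-recip}.
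\end{proof}

The field $L$ changes as $z$ moves along a line. The next lemma controls the symbol nonetheless.

\begin{lemma}\label{lem-pencil}
Let $P$ be a closed point of odd residue characteristic on a regular arithmetic surface, with maximal ideal $\mathfrak m$. Let $F_0\in\mathfrak m\smallsetminus\mathfrak m^2$, and suppose that $F_1$ has valuation $2m>0$ on the curve $F_0=0$. Then there is a nonzero linear form $\lambda_P(s,t)$ over $k(P)$ with the following property. Suppose that $st'-s't=1$ and $sF_0+tF_1\notin\mathfrak m^2$. Then on the curve $sF_0+tF_1=0$, the function $s'F_0+t'F_1$ is the $2m$th power of a uniformiser times a unit whose residue lies in $\lambda_P(s,t)k(P)^{\times2}$.
\end{lemma}

\begin{proof}
Write $\mathfrak m=(F_0,\pi)$ and $F_1=bF_0+c\pi^{2m}$ with $c$ a unit. Then $sF_0+tF_1=(s+tb)F_0+tc\pi^{2m}$. This lies outside $\mathfrak m^2$ exactly when $s+tb$ is a unit, and then $\pi$ is a uniformiser on its zero locus. On that locus
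\[s'F_0+t'F_1=\frac{c\,\pi^{2m}}{s+tb}.\]
Take $\lambda_P=c(s+tb)\bmod\mathfrak m$.
\end{proof}

Consider a line that contains an admissible point, and fix $z\wedge z'$ on it. Apply Lemma \ref{lem-pencil} at the base points $P$ of the pencil $B_3(\ell_U)$ on $\cC$ over the $S$-integers, trivialising $\cO(2)$ by the square of a linear form. Its hypotheses hold by Proposition \ref{prop-integral}(c). For all admissible $z$ on the line with $D\ne0$, we obtain
\begin{equation}\label{eq-key}
\sgn(z)=\prod_{v\in S}\epsilon_v(z,z')\cdot\prod_P\leg{\lambda_P(z)}{P}^{m_P}.
\end{equation}
The points $P$, the multiplicities $m_P=v_P(\fb)$ and the nonzero linear forms $\lambda_P$ depend only on the line.

\section{Counting points and lines}\label{sec-count}

\subsection{Reduction theory and averaging}\label{sec-avg}

Fix $\Sigma$, and enlarge $S$ so that the requirements on $\Sigma_p$ for large $p$ hold outside $S$. If $\alpha_1\in\Sel^\ur$ and $\alpha_2\in\Sel$, then every Hilbert symbol $(\alpha_1,\alpha_2)_\fq$ is trivial. By Proposition \ref{prop-rational}, the pairs in Theorem \ref{main4}(b) correspond to generic orbits with trivial stabiliser in $G(\Q)$. The triples that occur are split outside $S$, so there are finitely many. We fix one.

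We choose functions $\phi_v$ on $Z(\Q_v)$ such that $\int_{G(\Q_v)}\phi_v(h^{-1}z)\,dh$ is the indicator function of the local conditions on $(f_z,\alpha_1,\alpha_2)$. At infinity these conditions include $\rH(f_z)<1$.

For $p\notin S$, give $G(\Z_p)$ volume $1$ and let $\phi_p$ be the indicator function of $\{z\in Z(\Z_p):f_z\in\Sigma_p\}$. This works by Proposition \ref{prop-integral}(b).

For $v\in S$, take a nonnegative test function $\psi_v$ equal to $1$ on a large ball. Multiply it by the indicator function of the local conditions, and divide by its orbital integral. For finite $v$, the resulting $\phi_v$ is locally constant with compact support. For $v=\infty$, it is bounded, has bounded support, and is continuous almost everywhere.

To justify the boundedness, we check that every real orbit with $\Delta\ne0$ and $\rH<1$ meets a fixed ball. The map $z\mapsto f_z$ is surjective and its general geometric fibre is one orbit, so $I$ and $J$ generate the invariants. The real orbits in question are closed, so they contain vectors of minimal norm. A nonzero minimal vector has closed orbit \cite{RS}, and hence has $(I,J)\ne0$. By compactness, $\|z\|\ll\rH(f_z)$ on minimal vectors.

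Put $[G]=G(\Q)\backslash G(\A)$. Unfolding shows that our triple contributes
\begin{equation}\label{eq-avg}
\int_{[G]}\ \sum_{z\in Z(\Q)\ \rm generic}\phi_\infty(h_\infty^{-1}z/X)\prod_p\phi_p(h_p^{-1}z)\,\langle\alpha_1,\alpha_2\rangle\,dh .
\end{equation}
The sum in Theorem \ref{main4}(a) has the same description with $V_\HH$ in place of $Z$.

Fix a self-dual lattice in $W$, standard outside $S$, and a Euclidean norm compatible with the symplectic form. Moving the lattice by a lift of $h$ and rescaling gives a self-dual lattice $\cW_h\subset W_\R$. It carries the standard tensor structure at every $p\notin S$. The points in \eqref{eq-avg} are primitive Pl\"ucker vectors for $\cW_h$, multiplied by one of finitely many $S$-units. Scaling $z$ changes neither $K$ nor the $\alpha_i$, so we absorb these $S$-units into the $\phi_v$.

For a rational subspace $U$, let $\|U\|$ be the covolume of its lattice. For a fixed lattice we use the following known facts about flag varieties.
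\begin{itemize}
\item[(F1)] There are $O(X^5)$ Lagrangians and $O(X^6)$ isotropic $3$-spaces of covolume at most $X$. Write $U_i$ for an isotropic subspace of dimension $i$ with $\|U_i\|\le X_i$. There are $O((X_1^4X_4^4)^{1+\varepsilon})$ flags $U_1\subset U_4$ and $O((X_3^4X_4^2)^{1+\varepsilon})$ flags $U_3\subset U_4$ \cite{FMT}.
\item[(F2)] Rational Lagrangians equidistribute for the Tamagawa measure \cite[\S6]{Pe}. Consequently thin sets have density zero \cite{BL}.
\end{itemize}
The non-generic Lagrangians form a thin set, since the general $T$ has geometric Galois group $S_4$.

\subsection{Cutting off the cusp}

The space $[G]$ is covered by finitely many Siegel sets. On each of them, $\cW_h$ is a bounded distortion of a fixed lattice scaled by the weights $t_1^{\pm1}t_2^{\pm1}t_3^{\pm1}$. Here $t_i\ge1$, with $t_i=1$ if $\HH_i$ is not split, and the measure is $\prod t_i^{-2}\,d^\times t_i$ over the split factors. In estimates we order the factors so that $t_1\ge t_2\ge t_3$.

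\begin{proposition}\label{prop-cusp}
The lattice $\cW_h$ has $O(t_3^5X^5)$ generic Lagrangians of covolume at most $X$.
\end{proposition}

\begin{proof}
By (F1) we may assume that $\HH_1$ is split. Let $F=\Lambda_{1,\xi}$ be the rational Lagrangian on which the weights are $\mu_j=t_1^{-1}t_2^{\pm1}t_3^{\pm1}$. Only $t_2t_3/t_1\le t_3$ can exceed $1$. Replacing it by $1$ changes covolumes by a factor of at most $t_3$. So it suffices to prove the bound $O(X^5)$ when all $\mu_j\le1$.

A generic $\Lambda$ is transverse to $F$, since $B_1$ has no rational zero. It is therefore the graph of a rational symmetric matrix $A$. With $\mu=\mathrm{diag}(\mu_j)$, we have
\[\|\Lambda\|\asymp d(A)\,(\det\mu)^{-1}\,|\det(i+\mu A\mu)|,\qquad d(A)=[\Z^4+A\Z^4:\Z^4].\]
By (F1), there are $O(d^5)$ classes of $A$ modulo integral matrices with $d(A)\le d$. The last factor in the display changes boundedly when $A$ moves by $O(1)$. Hence the count is
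\[\ll\int\Bigl(\frac{X\det\mu}{|\det(i+\mu A\mu)|}\Bigr)^5dA=X^5\int|\det(i+A)|^{-5}\,dA\ll X^5.\qedhere\]
\end{proof}

The function $t_3^5\le(t_1t_2t_3)^{5/3}$ is integrable on $[G]$. So in \eqref{eq-avg} we may restrict $h$ to a compact set $\Omega$. By (F2), we may then take $\phi_\infty$ to be continuous, with compact support in the open set where $\Delta\ne0$ and the sign conditions hold. Each step costs an arbitrarily small multiple of $X^5$.

The same reductions apply to $V_\HH$. There, a quartic with no rational zero has nonzero leading coefficient. So all five coordinates have ranges $\gg1$, and the count is $O(X^5)$ uniformly in $h$.

\subsection{Lines through a point}

From now on $h\in\Omega$ and $\cW=\cW_h$. Put
\[\eta=\tfrac1{300},\qquad Q=X^{3/4+\eta},\qquad P_0=\tfrac\eta3\log X,\qquad R=X^2/Q^2=X^{1/2-2\eta}.\]
A \emph{point} is a primitive $z\in Z\cap\wedge^4\cW$ with $\|z\|\asymp X$. We write $M=\Lambda\cap\cW$ for its lattice. A \emph{line} now means the lattice $\ell_U\cap\wedge^4\cW$ for some $U$ with $Q/2<\|U\|\le Q$. It has covolume $\|U\|^2$. A \emph{flag} is a point on a line.

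A plane lattice of covolume $A$ has $O(X^2/A+1)$ primitive vectors of length $O(X)$. So a line has $O(R)$ points, and $O(R/m+1)$ of them lie over a given element of $\PP^1(\Z/m\Z)$. By (F1), there are $O(X^2Q^4)$ flags.

The lines through $z$ correspond to the primitive $\pm\zeta\in M^*$ with $Q/2<|\zeta|\,\|z\|\le Q$, by $U=\ker\zeta$. Call a point \emph{balanced} if the first minimum of $M$ is at least $X^{1/4-\eta/2}$. Call a line \emph{balanced} if its first minimum is at least $QX^{-\eta}$.

\begin{lemma}\label{lem-bal}
There are $o(X^5)$ unbalanced points, and $o(X^2Q^4)$ flags whose point or line is unbalanced. A balanced point lies on $(c_0+o(1))Q^4/\|z\|^3$ lines, for an absolute constant $c_0>0$. In a reduced basis of $M^*$, each coordinate of $\zeta$ has range $\gg X^{\eta/2}$.
\end{lemma}

\begin{proof}
Let $\nu_1\le\dots\le\nu_4$ be the minima of $M$. The coordinates of $\zeta$ have ranges $\asymp\nu_iQ/X$, which gives the last two claims.

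By (F1), there are $O(X^{4+\varepsilon}\nu^4)$ points with $\nu_1\asymp\nu$. The number of lines through each is
\[\ll\prod_i\max(1,\nu_iQ/X)\ll Q^4X^{-3}(X^{1/4}/\nu)^3.\]
Summing over dyadic $\nu\le X^{1/4-\eta/2}$ handles unbalanced points and their flags. By (F1) again, there are $O(Q^6X^{-2\eta+\varepsilon})$ unbalanced lines, and each has $O(R)$ points.
\end{proof}

\section{Uniformity estimates}\label{sec-sieve}

\begin{theorem}\label{th-tail}
Fix a compact set in $Z(\R)$ on which $\Delta\ne0$. Consider generic points $z$ with $z/X$ in this set and $\phi_p(z)\ne0$ for all $p\le P_0$. On average over $h\in\Omega$, only $o(X^5)$ of them have $p^2\mid\Delta(z)$ for some $p>P_0$.
\end{theorem}

We first prove a bound that holds uniformly in the lattice.

\begin{lemma}\label{lem-flag}
In any self-dual lattice in $W_\R$, the number of rational Lagrangians with minima $\asymp\nu_1\le\dots\le\nu_4$ is $\ll\prod_{1\le i\le j\le4}\max(1,\nu_i\nu_j)$. If a shortest vector is prescribed, the factors with $i=1$ may be omitted.
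\end{lemma}

\begin{proof}
If one such Lagrangian exists, then the lattice has a basis with Gram--Schmidt lengths $\asymp\nu_1,\dots,\nu_4,\nu_4^{-1},\dots,\nu_1^{-1}$. So it has $\ll\prod_j\max(1,\nu_1\nu_j)$ vectors $v$ of length $O(\nu_1)$. For each $v$, repeat the argument in the self-dual lattice $v^\perp/v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-tail}]
We may assume that $z$ is balanced. Let $Y$ be the locus $\Delta=d\Delta=0$ in the Lagrangian Grassmannian. It has codimension at least $2$, because the discriminant of a symmetric matrix is a squarefree polynomial. At a zero of $\Delta$ outside $Y$, the quartic $g$ has one double root and two simple roots, and $T$ and the $B_i$ have cyclic vectors. Indeed, if any of these conditions fails, then $d\Delta=0$.

\medskip\noindent\textbf{Step 1: $z$ reduces into $Y$ modulo $p$.}
This is a version of Ekedahl's sieve \cite{Ek}. Lines form a variety of dimension $12$, and those meeting $Y$ form one of dimension at most $11$. Choose a nonzero integral form $C(U)$ that vanishes on the latter. By (F2), we may discard the points $z$ such that $C$ vanishes on every line through $z$.

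Working modulo $p$, put $Y_0=Y$. Let $Y_{i+1}$ be the set of points all of whose lines lie in $Y_i$. These are closed sets of bounded degree. The set $Y_4$ is empty, because any two Lagrangians are joined by a chain of four lines.

Suppose that $z$ reduces into $Y_i\smallsetminus Y_{i+1}$. By Lemma \ref{lem-bal}, at least half of the lines through $z$ have $C(U)\ne0$ and do not reduce into $Y_i$. Such a line meets $Y_i$ in $O(1)$ points modulo $p$, and $p\mid C(U)$. So each line accounts for
\[\ll\frac{\log X}{\log\log X}\Bigl(\frac R{P_0}+1\Bigr)=o(R)\]
points. Summing over the $O(Q^6)$ lines and dividing by $Q^4/X^3$ gives $o(X^5)$.

From now on, $z$ reduces into $Y$ modulo no prime exceeding $P_0$.

\medskip\noindent\textbf{Step 2: $p\le X^{1/4}$.}
The directions $\zeta\otimes\zeta$ span the tangent space at $z$. So on at least half of the lines through $z$, it is a simple zero of the sextic $\Delta$ modulo $p$. Each simple zero lifts uniquely modulo $p^2$. Each line therefore accounts for $\ll\sum_{P_0<p\le X^{1/4}}(R/p^2+1)=o(R)$ points, and we conclude as before.

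\medskip\noindent\textbf{Step 3: $X^{1/4}<p\le X^{5/4}$.}
Choose the chart over $\Z_p$ so that $a$ is a unit and the double root is $0$. Then $p^2\mid\det T$, and $T$ has corank one modulo $p$. So $Tw\equiv0\pmod{p^2}$ for some primitive $w$. Modulo $p$, the vector $w$ lies in both the kernel and the image of $T$, so it is isotropic. We may thus choose bases of the first two factors with $w\equiv e_0\otimes e_0$. Put $v_0=w\otimes e_0+Tw\otimes e_1$.

Define a self-dual lattice $\cW'$ by modifying $\cW$ at $p$: replace the basis vectors $e_{000}$ and $e_{111}$ by $p^{-1}e_{000}$ and $pe_{111}$. This lattice depends only on the point $e_{000}\in\PP^1(\F_p)^3$, so there are $(p+1)^3$ possibilities. It contains $v_0/p$. It also contains $M$, which is orthogonal to $v_0$.

Let $p\asymp P$, with $P$ dyadic, and let $\nu_1\le\dots\le\nu_4$ be the minima of $\Lambda\cap\cW'$. This lattice contains $M$ with index $p$, so
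\[\nu_1\nu_2\nu_3\nu_4\asymp X/P,\qquad \nu_4\ll X^{1/4+3\eta/2}.\]
We fix the $\nu_i$ dyadically, at the cost of a power of $\log X$. Let $c>0$ be a small constant. If $\nu_1\ge c$, then Lemma \ref{lem-flag} bounds the count by $O(P\cdot P^3(X/P)^5)=O(X^{19/4})$.

Suppose that $\nu_1<c$, and let $v$ be a shortest vector of $\Lambda\cap\cW'$. Then $v\notin\cW$, so its coordinate $v_{000}$ has valuation $-1$. By a change of bases that is trivial modulo $p$, we arrange that $v_{100}=v_{010}=v_{001}=0$. Cayley's hyperdeterminant is then
\[\Det v=v_{000}^2v_{111}^2+4v_{000}v_{011}v_{101}v_{110}.\]
We claim that $v_{011}$, $v_{101}$ and $v_{110}$ are units. Suppose, say, that $p\mid v_{110}$. Then the quadratic covariant
\[\det(sv_{**0}+tv_{**1})=v_{000}v_{110}s^2+v_{000}v_{111}st-v_{011}v_{101}t^2\]
is $p$-integral. It is an element of $\HH_3^0$ with bounded denominator and size $O(c^2)$, so it is zero. A pencil of singular $2\times2$ matrices has a common kernel or a common image. So $v\in\Lambda_{i,\xi}$ for some $i\in\{1,2\}$ and a unique, hence rational, $\xi$. This contradicts the genericity of $z$, and proves the claim.

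Now apply the Hecke correspondence given by $\mathrm{diag}(1,p)$ in all three factors. It takes $h$ to a point $h'$ with $t_i\ll p$. The lattice $\cW_{h'}$ has local basis $p^{i+j+l-3/2}e_{ijl}$, so it contains $v'=p^{1/2}v$. By the claim, $p$ divides $\Det v'$ exactly once. Moreover, $v'$ reduces modulo $p$ to a vector tangent to the cone of pure tensors at the unique point $e_{111}$. Hence $(h',v')$ determines $p$ up to $O(1)$ choices, and then determines $h$ and $\cW'$.

The correspondence preserves Haar measure. So the average number of triples $(p,\cW',v)$ is bounded by the integral over $t_i\ll P$ of
\[\#\{v'\in\cW_{h'}:|v'|\ll V,\ \Det v'\ne0\},\qquad V=\nu_1P^{1/2}.\]
The coordinates of $v'$ have ranges $Vt_1^{\pm1}t_2^{\pm1}t_3^{\pm1}$. The three smallest are
\[r_0=\frac V{t_1t_2t_3},\qquad r_1=\frac{Vt_3}{t_1t_2},\qquad r_2=\frac{Vt_2}{t_1t_3}.\]
If these three coordinates vanish, together with the one of range $Vt_2t_3/t_1$ or the one of range $Vt_1/(t_2t_3)$, then $\Det v'=0$. So the latter two ranges are $\gg1$, and $V\gg1$. The count is therefore
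\[\ll V^8\max\bigl\{1,r_0^{-1},(r_0r_1)^{-1},(r_0r_1r_2)^{-1}\bigr\}\ll V^8(t_1t_2t_3)^2 .\]
When fewer factors are split, all ranges must be $\gg1$ and the count is $O(V^8)$. In every case the integral is $O(V^8\log^3X)$.

Put $\nu^+=\max(1,\nu)$. By Lemma \ref{lem-flag} and the inequality $\nu_1\nu_2^+\le\nu_2$, the number of points is, up to logarithms,
\[\ll P^4\nu_1^8(\nu_2^+\nu_3^+\nu_4^+)^4\le(P\nu_1\nu_2\nu_3^+\nu_4^+)^4.\]
There are three cases.
\begin{itemize}
\item If $\nu_3\ge1$, this is $O(X^4)$.
\item If $\nu_3<1\le\nu_4$, then $\nu_1\nu_2\ll(X/(P\nu_4))^{2/3}$, and we get $O(X^{14/3+2\eta})$.
\item If $\nu_4<1$, then $\nu_1\nu_2\ll(X/P)^{1/2}$, and we get $O(X^{9/2})$.
\end{itemize}

\medskip\noindent\textbf{Step 4: $p>X^{5/4}$.}
As in \cite[\S5]{SSS}, we fibre over the field $K$. Since $f_z$ has no triple root modulo $p$, the index of its order is divisible by $p$. So $|\Disc K|\ll X^{7/2}$. The root $\theta$ of $f_z$ has trace zero, size $O(X)$ and bounded content. Hence each $K$ arises from $O(1+X^2|\Disc K|^{-1/2})$ polynomials.

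Unfold the integral over $h$. The classes $\alpha_i$ have even valuations outside $S$ and the primes dividing $\Delta$. So there are $O(X^\varepsilon\#\Cl(K)[2]^2)$ rational orbits over each $f$.

The orbital integrals are bounded at places in $S$, and are at most $1$ at other primes where $f$ is maximal. At any remaining prime $q$, each $B_i$ has a cyclic vector modulo $q$. Its self-dual lattice is then $x\Z_q[\theta]$, with $x^2$ determined up to $\Z_q[\theta]^\times$. There are $O(1)$ such lattices. So the product of the orbital integrals is $O(X^\varepsilon)$.

Finally, $\#\Cl(K)[2]\ll|\Disc K|^{0.28}$ by \cite[Theorem 1.1]{BSTTTZ}, and $\sum_{|\Disc K|\le d}\#\Cl(K)[2]\ll d$ by \cite{Bh}. With $d=X^{7/2}$, the total is $\ll X^\varepsilon(d^{1.28}+X^2d^{0.78})\ll X^{4.74}$.
\end{proof}

The same estimate holds for $V_\HH$, with a shorter proof. Step 1 is Ekedahl's sieve on affine space. For $P_0<p\le X^{3/4}$, Hensel's lemma in a coordinate direction gives $O(X^4(X/p^2+1))$ points outside $Y$ with $p^2\mid\Delta$. For $p>X^{3/4}$, Step 4 applies with one class in place of two, and gives $O(X^{9/2+\varepsilon})$.

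\section{Average $4$-torsion in the class groups of cubic fields}\label{sec-proofs}

\subsection{The modulus of a typical line}

\begin{lemma}\label{lem-modulus}
Let $F\in\Z[x_1,\dots,x_r]$ be a squarefree form of bounded degree $d\ge1$, with coefficients $X^{O(1)}$. Suppose that the coefficient of $x_r^d$ is nonzero, and that $F$ is nonzero modulo every $p>P_0$. In a box about the origin with sides between $X^{\eta/3}$ and $O(X)$, all but a proportion $o(1)$ of the integer points $x$ satisfy the following.
\begin{enumerate}
\item[\rm(i)] There is no $p>P_0$ modulo which $x$ is a singular point of $F=0$.
\item[\rm(ii)] Some $p>P_0$ divides $F(x)$ to an odd power.
\end{enumerate}
\end{lemma}

\begin{proof}
There are $O(\log X/\log\log X)$ primes dividing the leading coefficient. Each one exceeding $P_0$ divides $F(x)$ for a proportion $O(1/P_0)$ of the $x$. We discard these $x$. We also discard those for which the discriminant of $F$ in $x_r$ vanishes.

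Fix $x_1,\dots,x_{r-1}$. A prime violating (i) divides this discriminant. So there are again $O(\log X/\log\log X)$ such primes, each affecting a proportion $O(1/P_0)$ of the $x_r$.

If (ii) fails, then $mF(x)$ is a square for one of the $X^{o(1)}$ squarefree integers $m$ composed of primes up to $P_0$. For a given $m$, Weil's bound shows that this excludes about half of the classes of $x_r$ modulo every prime, with $O(\log X)$ exceptions. The large sieve then saves a fixed power of $X$.
\end{proof}

Let $z$ be balanced and admissible. Apply the lemma to $\cN$, viewed as a quartic form in $\zeta$ with its bounded denominator cleared. By Proposition \ref{prop-integral}(c), outside $S$ this is the norm form of an ideal of the field $L$. So the hypotheses hold.

Modulo $p$, the form $\cN$ is a product of four linear forms over $\bar\F_p$. By (i), at most one of them vanishes at $\zeta$. Thus above each $p>P_0$ there is at most one base point $P$. It has residue field $\F_p$, and $m_P=v_p(\cN)$. So for all but a proportion $o(1)$ of the lines through $z$, formula \eqref{eq-key} becomes
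\begin{equation}\label{eq-final}
\sgn=\prod_{v\in S}\epsilon_v\cdot\kappa\cdot\leg{\lambda}{q}
\end{equation}
on the admissible points of the line. Here $\kappa$ is periodic modulo $\prod_{p\le P_0}p$, and $\lambda$ is a linear form that is nonzero modulo each prime factor of $q$. The integer $q>1$ is the product of the primes $p>P_0$ with $v_p(\cN)$ odd. The resultant $\cN^2$ is a quartic form in $z\wedge z'$, so
\[q\ll Q^4=X^{3+4\eta}.\]

\subsection{Proof of Theorem \ref{main4}(b)}\label{sec-off}

Let $\mathcal A$ be the set of generic points that satisfy the conditions at all primes and the sign conditions at infinity. Put $\Phi(z)=\phi_\infty(z/X)\,\|z/X\|^3\prod_{p\in S}\phi_p(z)$. By Lemma \ref{lem-bal}, the integrand of \eqref{eq-avg} equals
\begin{equation}\label{eq-flags}
\frac{X^3}{c_0Q^4}\sum_{\text{lines }\ell}\ \sum_{z\in\ell\cap\mathcal A}\Phi(z)\sgn(z)+o(X^5).
\end{equation}
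We must show that the double sum is $o(X^2Q^4)$ on average over $\Omega$.

Fix $\delta>0$. Call a flag in \eqref{eq-flags} with $\Phi(z)\ne0$ \emph{good} if
\begin{itemize}
\item its point and its line are balanced;
\item its line satisfies \eqref{eq-final};
\item $|D|_v\ge\delta$ for all $v\in S$, where at infinity we first scale $z$ and $\zeta$ to length one.
\end{itemize}
At each $v\in S$, the polynomials $\zeta\mapsto D$ that occur lie in a compact set of nonzero polynomials. So by Lemmas \ref{lem-bal} and \ref{lem-modulus}, the flags that are not good number at most $(\varepsilon(\delta)+o(1))X^2Q^4$, where $\varepsilon(\delta)\to0$ as $\delta\to0$.

By compactness, there is an integer $m_\delta$, composed of primes in $S$, with the following property. For finite $v\in S$, neither $\phi_v$ nor $\epsilon_v$ changes when the point of a good flag moves along its line by a multiple of $m_\delta$. Put
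\[m=m_\delta\prod_{p\le P_0}p^2\le X^\eta,\qquad H=\lfloor X^{1/4-4\eta}\rfloor.\]

Consider a line that has a good flag. It has a basis of vectors of length $O(QX^\eta)$. At least one basis vector $e$ has $\lambda(e)\not\equiv0\pmod q$. Partition the line into progressions of length $H$ and common difference $me$. Each has diameter $O(X^{1-\eta})$.

Keep only the progressions that contain a good flag. There are $O(Q^6R)=O(X^2Q^4)$ terms in these altogether. Along each of them, the factors $\epsilon_v$ and $\kappa$ are constant, the conditions at all $p\le P_0$ hold, and $\Phi$ varies by $o(1)$.

A term of such a progression that is not in $\mathcal A$ is of one of three kinds.
\begin{itemize}
\item It is divisible by a prime $p>P_0$. A balanced line has $O(R/P_0)$ such terms.
\item It is primitive but not generic.
\item It is primitive and generic, and $p^2\mid\Delta$ for some $p>P_0$.
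\end{itemize}
By (F2), Theorem \ref{th-tail} and Lemma \ref{lem-bal}, these terms number $o(X^2Q^4)$ on average over $\Omega$. We may therefore include them, using the right side of \eqref{eq-final} as their sign.

Put $q'=q/\gcd(q,\lambda(e))$, so that $q'>1$. Since $\gcd(m,q)=1$, the sum over a complete progression is a bounded multiple of
\[\sum_{1\le j\le H}\leg{j+j_0}{q'}\]
for some integer $j_0$, with an error of $o(H)$. We have $q'\ll X^{3+4\eta}$ and $3+4\eta<13(\frac14-4\eta)$. So Hypothesis C shows that this sum is $o(H)$.

The double sum is thus $O(\varepsilon(\delta)X^2Q^4)+o(X^2Q^4)$ on average. Letting $\delta\to0$ completes the proof. \qed

\subsection{Proof of Theorem \ref{main4}(a)}

By \S\ref{sec-count}, we must treat a sum over the points $B$ of size $O(X)$ in a fixed lattice in $V_\HH$. Fix an anisotropic vector $e\in\HH^0$, and enlarge $S$ so that $e$ is integral of unit norm outside $S$. Lift $B$ to an operator $T$, and put
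\[F_0=\det(x-T),\qquad F_1=\langle e,\adj(x-T)e\rangle .\]
The operator $T+jee^*$ has characteristic polynomial $F_0-jF_1$ and the same $F_1$. By \eqref{eq-trace}, its class $\alpha$ is represented by $F_1(\theta)$. Hence
\[\langle\alpha,\alpha\rangle=\prod_\fq\chi_\alpha(\fq)^{v_\fq(F_1(\theta))/2}.\]

The resultant of $F_0$ and $F_1$ is a constant times $N^2$, where $N=\det(e,Te,T^2e)$. The factors above $S$ are locally constant where $N\ne0$. Lemma \ref{lem-pencil}, applied on the affine line over the $S$-integers, shows that the other factors have product $\prod_P\bigl(\frac{\lambda_P(1,-j)}P\bigr)^{m_P}$. The proof of that lemma shows that the coefficient of $j$ in $\lambda_P$ is nonzero when $P$ is a simple root of $F_1$.

Let $T_1$ be the compression of $T$ to $e^\perp$, and let $w$ be the projection of $Te$ to $e^\perp$. Up to constants, $N=\det(w,T_1w)$, and $F_1$ is the characteristic polynomial of $T_1$. So $N$ is a squarefree cubic form coprime to $\Disc F_1$.

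By Ekedahl's sieve and Lemma \ref{lem-modulus}, all but $o(X^5)$ points have the following two properties. First, no $p>P_0$ divides $w$, or divides both $N$ and $\Disc F_1$. Second, some $p>P_0$ divides $N$ to an odd power. For these points, each $p>P_0$ dividing $N$ lies below a single base point, which is rational and is a simple root of $F_1$. So \eqref{eq-final} holds along $B+\Z ee^*$, with $1<q\ll X^3$ and with the coefficient of $j$ prime to $q$.

Now split into progressions as in \S\ref{sec-off}, with common difference $m\,ee^*$ and length $H=\lfloor X^{9/10}\rfloor$. We may complete the progressions, by Hilbert irreducibility and the estimate at the end of \S\ref{sec-sieve}. Since $q\ll H^{10/3}$, Burgess's theorem shows that each contributes $o(H)$. \qed

\subsection{Proofs of Theorems \ref{main1}, \ref{main2} and \ref{main3}}

For any finite abelian group $A$, orthogonality gives
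\[\sum_{\chi^2=1}\ \sum_{x\in A[2]}\chi(x)=\#A[2]\cdot\#(A[2]\cap2A)=\#A[4].\]
By class field theory, $\Sel^\ur(K)$ is the group of characters of $\Cl(K)$ of order dividing $2$. The map $\Sel(K)\to\Cl(K)[2]$ is surjective, with kernel of order $2^u$. Hence
\[2^u\#\Cl(K)[4]=\sum_{\alpha_1\in\Sel^\ur(K)}\ \sum_{\alpha_2\in\Sel(K)}\langle\alpha_1,\alpha_2\rangle .\]
The terms with $\alpha_1=1$ contribute $2^u\#\Cl(K)[2]$. The other terms with $\alpha_2=1$ contribute $\#\Cl(K)[2]-1$. By Theorem \ref{main4}, the remaining terms sum to $o(X^5)$ over $\Sigma_X$. This proves the first part of Theorem \ref{main3}.

Now take $A=\Cl^+(K)$, and let $A_0\subset A[2]$ be the kernel of $A\to\Cl(K)$. Only the characters trivial on $A_0$ contribute to the orthogonality sum. The map $\Sel^+(K)\to\Cl(K)[2]$ has image $A[2]/A_0$. Its kernel is the group of totally positive units modulo squares, which has order $\#A_0$. Therefore
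\[\#\Cl^+(K)[4]=\sum_{\alpha_1\in\Sel^\ur(K)}\ \sum_{\alpha_2\in\Sel^+(K)}\langle\alpha_1,\alpha_2\rangle ,\]
and the second part follows in the same way.

The families in Theorem \ref{main2} are acceptable, and have $\asymp X^5$ members of height less than $X$. By the main theorem of \cite{BHS}, the average size of $\Cl(K)[2]$ over them is $(5+\rho)/4$ for totally real fields and $(3+\rho)/2$ for complex fields. The average size of $\Cl^+(K)[2]$ for totally real fields is $2+\rho/2$. Substituting these values into Theorem \ref{main3} gives Theorem \ref{main2}. Theorem \ref{main1} is the case $n=1$. \qed

\end{document}
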